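\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CH}{{\rm CH}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Br}{{\rm Br}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Nm}{{\rm Nm}}
\newcommand{\Spec}{{\rm Spec\,}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Gm}{{\mathbb G}_m}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
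\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}

\begin{document}
\title[Stable $\A^1$-connectedness of moduli of vector bundles]{Stable $\A^1$-connectedness of moduli of rank three bundles on a curve of genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every curve of genus two, a smooth projective model of the moduli space of rank three vector bundles with trivial determinant is stably $\A^1$-connected, that is, universally $\CH_0$-trivial. The same holds in every rank and degree whose greatest common divisor divides six. The proof uses a lifting theorem for twisted bundles on a curve. From that theorem we also deduce, in all genera and ranks, that retract rationality, $\A^1$-connectedness and stable $\A^1$-connectedness of the moduli space depend only on the Jacobian of the curve up to isogenies of degree prime to the rank.
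\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic zero and $C$ a smooth projective curve over $k$ of genus $g\geq 2$. For $\cL\in\Pic(C)$, let $M_C(r,\cL)$ be the coarse moduli space of stable bundles of rank $r$ and determinant $\cL$, and put $M_C(r)=M_C(r,\cO_C)$. Hogadi and Yadav \cite{HY} showed that the \emph{stack} of all bundles of given rank and determinant is $\A^1$-connected; for semistable bundles see \cite{CC,DP}. They also pointed out that a stack and its coarse space can behave differently. For the coarse space the question belongs to the classical rationality problem, because a smooth projective variety satisfies
\begin{equation}\label{chain}
\text{rational}\Rightarrow\text{retract rational}\Rightarrow\A^1\text{-connected}\Rightarrow\text{stably }\A^1\text{-connected}.
\end{equation}
The last property amounts to universal triviality of $\CH_0$, or to an integral Chow decomposition of the diagonal (see \cite[Section 1]{FL}). All four properties are birational invariants. Throughout, we attribute them to a smooth variety when they hold for its smooth projective models.

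By King and Schofield \cite[Theorem 1.1 and the discussion after it]{KS},
\begin{equation}\label{ks}
M_C(r,\cL)\ \text{ is birational to }\ M_C(h)\times\A^{(r^2-h^2)(g-1)},\qquad h=\gcd(r,\deg\cL).
\end{equation}
So $M_C(r,\cL)$ is rational when $h=1$. It is also rational when $g=h=2$, since then $M_C(2)$ is open in $\P^3$ by Narasimhan and Ramanan \cite{NR}. To our knowledge, in characteristic zero no other case was known to have even the weakest property in \eqref{chain}. The next case in genus two is $M_C(3)$, an open subset of the double cover of $\P^8$ branched along the Coble sextic \cite{La,Or}. Our main result concerns this eightfold.

\begin{theorem}\label{main}
$M_C(3)$ is stably $\A^1$-connected for every curve $C$ of genus two.
\end{theorem}

The generic point of $M_C(3)$ does not come from a vector bundle. It comes from a module over a central simple algebra $A$ of degree three, and this is why the connectedness of the stack does not apply. We deform $A$ along a rational curve until it splits. The algebra is split by a divisor $D$ of degree six on $C$, given by the fibration $M_C(3)\dashrightarrow\P^4$ of Bolognesi and Brivio \cite{BB}. We show that to carry $A$ along a pencil through $D$, it is enough to carry along a function whose norm is a cube (Proposition \ref{extend}). A Chern number computation modulo three then produces such a pencil and function (Proposition \ref{pencil}). The use of tori and transfers follows the work of Saltman \cite{Sa} and of Colliot-Th\'el\`ene and Sansuc \cite{CTS} on generic division algebras.

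The rational curve is only found after a field extension of degree prime to three. This suffices for zero-cycles, but we do not prove that $M_C(3)$ is $\A^1$-connected, and the last implication in \eqref{chain} is strict in general \cite{FL}. Theorem \ref{main} extends to other ranks and degrees as follows.

\begin{theorem}\label{six}
Let $C$ have genus two. If $\gcd(r,\deg\cL)$ divides $6$, then $M_C(r,\cL)$ is stably $\A^1$-connected.
\end{theorem}

In \cite{HY}, bundles of a given rank are classified up to $\A^1$-concordance by their determinant, that is, by their class in $K_0$. We need a twisted and relative form of this, which holds in every genus: a twisted bundle deforms as soon as its class in $K_0$ does (Proposition \ref{lift}). Since correspondences act on $K_0$, it has a second application.

\begin{theorem}\label{isog}
Let $C$ and $C'$ be curves of genus at least two, with Jacobians $J$ and $J'$. Suppose that there are homomorphisms $J\to J'\to J$ whose composite is multiplication by an integer prime to $h$. If $M_{C'}(h)$ is retract rational, $\A^1$-connected or stably $\A^1$-connected, then so is $M_C(h)$.

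In particular, whether $M_C(r,\cL)$ has one of these properties depends only on $h=\gcd(r,\deg\cL)$ and on the unpolarized abelian variety $J$ up to isogenies of degree prime to $h$.
\end{theorem}

\section{Twisted bundles on a curve up to $R$-equivalence}\label{twisted}

In this section $g\geq2$ and $h$ are arbitrary, and $M=M_C(h)$. All fields contain $k$. Fix $x_0\in C(k)$ and write $\cO(1)=\cO_C(x_0)$.

Let $X$ be a smooth projective variety with function field $K$, generic point $\eta\in X(K)$ and a point $o\in X(k)$. Two points of $X(F)$ are \emph{$R$-equivalent} if they are joined by a chain of morphisms $\P^1_F\to X_F$. We use the following standard facts.
\begin{itemize}
\item $X$ is $\A^1$-connected if and only if $X(F)/R$ is a point for all $F$, if and only if $\eta$ is $R$-equivalent to $o$ (\cite[Corollary 2.4.4]{AM}, \cite[Lemma 2.9]{FL}).
\item $X$ is stably $\A^1$-connected if and only if $\CH_0(X_F)=\Z$ for all $F$, if and only if $[\eta]=[o]$ in $\CH_0(X_K)$ (\cite[Section 1 and Lemma 2.2]{FL}).
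\item The specialization map $X(F((w)))\to X(F)$ preserves $R$-equivalence (\cite[Lemma 2.8]{FL}).
\end{itemize}

\begin{definition}
Let $A$ be an Azumaya algebra of degree $h$ on a regular $k$-scheme $Y$. An \emph{$A$-bundle} on $C_Y$ is a coherent right $A\otimes\cO_{C_Y}$-module which is locally free over $\cO_{C_Y}$. Its \emph{rank} is its rank over $\cO_{C_Y}$ divided by $h^2$. The Grothendieck group of $A$-bundles is denoted by $K_0(C_Y,A)$.
\end{definition}

An $A$-bundle of integral rank is locally free over $A\otimes\cO_{C_Y}$. Over a field $F$, Morita equivalence turns an $A$-bundle $E$ of rank $a$ into a vector bundle $E^\natural$ of rank $ah$ on $C_{\overline F}$. Put
\[
SK_0(C_F,A)=\ker\big(K_0(C_F,A)\to K_0(C_{\overline F})=\Z\oplus\Pic(C_{\overline F})\big).
\]
This group vanishes when $A$ is split. By restriction and corestriction it is always killed by $h$.

A universal bundle $\cU$ exists \'etale locally on $M$ and is unique up to a line bundle from the base. Hence $\cA=\End(\cU_{x_0})$ and $\cE=\mathcal{H}om(\cU_{x_0},\cU)$ descend to an Azumaya algebra on $M$ and an $\cA$-bundle of rank one on $C_M$. Conversely, let $E$ be an $A$-bundle of rank one over a field $F$, with $E^\natural$ stable of trivial determinant. It defines a point $y\in M(F)$, and a generator of the $A$-module $E_{x_0}$ gives an isomorphism $(\cA_y,\cE_y)\cong(A,E)$.

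\begin{definition}
A \emph{pair} over $F$ consists of a central simple $F$-algebra $A$ of degree $h$ and a class $b\in SK_0(C_F,A)$. The pair of a point $y\in M(F)$ is $(\cA_y,[\cE_y]-[\cA_y])$.
\end{definition}

\subsection{Lifting via Ext classes}
Let $B$ be a regular semilocal domain containing $k$, with residue fields $F_1,\dots,F_n$. Let $A$ be an Azumaya $B$-algebra of degree $h$. A subscript $i$ denotes restriction to $C_{F_i}$. For an $A$-bundle $V$ on $C_B$ and $m\gg0$, Serre vanishing shows that
\begin{equation}\label{serre}
\Hom_A(A(-m),V)\longrightarrow\prod_i\Hom_A(A_i(-m),V_i)\quad\text{is surjective.}
\end{equation}

\begin{lemma}\label{represent}
For every $\xi\in K_0(C_B,A)$ of rank one there is an $A$-bundle $E$ of rank one on $C_B$ with $[E_i]=\xi_i$ for all $i$.
\end{lemma}
\begin{proof}
Every $A$-bundle is a quotient of some $A(-m)^a$, and the kernel is an $A$-bundle. So $\xi=[V]-a[A(-m)]$ with $V$ of rank $a+1$. Let $l\gg0$. A general map $A_i(-l)^a\to V_i$ is the inclusion of a subbundle. Indeed, over $\overline{F_i}$ it is a general map $\cO(-l)^{ah}\to V_i^\natural$, and such a map drops rank in codimension $h+1\geq2$. Lift these maps by \eqref{serre}. The cokernel $E'$ is an $A$-bundle of rank one, and
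\[
\xi=[E']+a[A(-l)]-a[A(-m)].
\]
Over a field, twisting any $A$-bundle of rank one by $\cO(1)$ adds $[A\otimes\cO_{x_0}]$ to its class. Therefore $E=E'(a(m-l))$ has the required property.
\end{proof}

Call two $A$-bundles of rank one over a field \emph{neighbours} if they contain a common submodule such that both quotients are simple and supported at the same closed point $x$. The two quotients are then isomorphic, because $A\otimes F(x)$ is a simple algebra.

\begin{lemma}\label{neighbours}
Over a field $F$, two $A$-bundles $E,E'$ of rank one with the same class in $K_0(C_F,A)$ are joined by a chain of neighbours.
\end{lemma}
\begin{proof}
Identify both generic fibres with $A_{F(C)}$, and put $I=E\cap E'$. For a closed point $x$ let $d_x$ be the length of $(E/I)_x$ minus the length of $(E'/I)_x$. In the localization sequence
\[
K_1(A_{F(C)})\longrightarrow\bigoplus_x\Z\longrightarrow K_0(C_F,A)
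\]
the element $(d_x)$ maps to $[E]-[E']=0$. The group on the left is a quotient of $A_{F(C)}^\times$. So after multiplying $E'$ on the left by a unit of $A_{F(C)}$ we may assume that every $d_x$ is zero.

Suppose that $E_x\neq E'_x$. Choose $I\subset E_0\subset E$ and $I\subset I'\subset E'$ such that $E/E_0$ and $I'/I$ are simple and supported at $x$. Then $E''=E_0+I'$ satisfies $E''/E_0\cong I'/I$, so it is a neighbour of $E$. The numbers $d_x$ for $E''$ and $E'$ still vanish, and $E''\cap E'$ strictly contains $I$. We conclude by induction on the length of $E'/I$.
\end{proof}

As in \cite{HY}, we now deform bundles by moving extension classes.

\begin{proposition}\label{lift}
For each $i$ let $E^{(i)}$ be an $A_i$-bundle of rank one on $C_{F_i}$. Suppose that some $\xi\in K_0(C_B,A)$ satisfies $\xi_i=[E^{(i)}]$ for all $i$. Then there is an $A$-bundle $E$ on $C_B$ with $E_i\cong E^{(i)}$ for all $i$.
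\end{proposition}
\begin{proof}
By Lemmas \ref{represent} and \ref{neighbours} it is enough to prove the following. Given an $A$-bundle $E$ of rank one on $C_B$, we can replace one closed fibre, say $E_1$, by a neighbour $E'$ without changing the other closed fibres.

Let $E_0$ be the common submodule of $E_1$ and $E'$, with quotients supported at $x$. For $m\gg0$ choose a map $A_1(-m)\to E_0$ which is an isomorphism at $x$, and choose injections $A_i(-m)\to E_i$ for $i\neq1$. Lift them to $\sigma:A(-m)\to E$. Since $\sigma$ is injective on the closed fibres, it is injective and its cokernel $T$ is finite and flat over $B$. The cokernel of $A_1(-m)\to E'$ is isomorphic to $T_1$, as the two agree away from $x$ and are both simple at $x$. Thus $E'$ is an extension of $T_1$ by $A_1(-m)$.

The group $\Ext^1_A(T,A(-m))$ consists of the global sections of the cokernel of $\mathcal{H}om_A(\sigma,A(-m))$. This sheaf has finite support over $B$ and its formation commutes with base change. Hence
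\[
\Ext^1_A(T,A(-m))\longrightarrow\prod_i\Ext^1_A(T_i,A_i(-m))
\]
is surjective. Choose an extension which restricts to $E'$ for $i=1$ and to $E_i$ for $i\neq1$. Its middle term is flat over $B$ with locally free closed fibres, so it is an $A$-bundle.
\end{proof}

\begin{remark}\label{det}
Suppose that $B$ is a localization of a polynomial ring over a field, and that each $(E^{(i)})^\natural$ is stable with trivial determinant. The determinant of $E^\natural$ defines a morphism $\Spec B\to\Pic^0(C)$. It is constant, because an abelian variety contains no rational curve. Since stability is an open condition, $E$ defines a morphism $\Spec B\to M$.
\end{remark}

\subsection{Pairs and $R$-equivalence}
Fix a smooth projective compactification $X$ of $M$ and a point $o\in M(k)$.

\begin{theorem}\label{class}
Let $F$ be a field.
\begin{enumerate}
\item Two points of $M(F)$ with isomorphic pairs are $R$-equivalent in $X(F)$. In particular, a point whose algebra is split is $R$-equivalent to $o$.
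\item If $U\subset M$ is a dense open subset, then every pair over $F$ is the pair of a point of $U(F)$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (1), apply Proposition \ref{lift} and Remark \ref{det} to the semilocal ring of $\A^1_F$ at $0$ and $1$, with constant $A$ and $\xi$. The last assertion follows because $SK_0$ vanishes for a split algebra.

For (2), let $(A,b)$ be a pair. By Lemma \ref{represent}, the class $\xi=[A]+b$ is the class of an $A$-bundle on $C_F$. Let $z\neq0$ be a closed point of $\A^1_F$ whose residue field splits $A$. Prescribe this bundle at $0$, and at $z$ prescribe the bundle of any point of $U(k)$. Its class is $\xi_z$, since $b$ vanishes over $F(z)$. Proposition \ref{lift} gives a family over an open subset of $\A^1_F$ containing $0$ and $z$. It has trivial determinant as in Remark \ref{det}, and all but finitely many of its fibres lie in $U$. Its fibres over $F$-points all have the class $\xi$. To see this, extend the family to a coherent module on $C\times\P^1_F$ and use that all $F$-points have the same class in $K_0(\P^1_F)$.
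\end{proof}

\section{Rank three bundles on a curve of genus two}\label{genus2}

In this section we prove Theorem \ref{main}. Here $g=2$ and $M=M_C(3)$. Let $K=k(M)$ and let $(A,E)=(\cA_\eta,\cE_\eta)$. Fix a line bundle $N$ of degree two on $C$. The bundle $H=N^{\otimes3}$ is very ample and $|H|\cong\P^4$. The next lemma is the generic form of the fibration studied in \cite{BB}.

\begin{lemma}\label{divisor}
There is a divisor $D\in|H|(K)$, lying over the generic point of $|H|$, and an exact sequence of $A$-modules
\[
0\longrightarrow A\otimes N^{-1}\longrightarrow E\longrightarrow T\longrightarrow0
\]
in which $T$ is a free $\cO_D$-module of rank three. In particular, the \'etale $K$-algebra $\cO_D$ splits $A$.
\end{lemma}
\begin{proof}
A bundle $V$ of rank three and trivial determinant has $\chi(V\otimes N)=3$. Consider those $V$ for which $h^1(V\otimes N)=0$ and the evaluation map $H^0(V\otimes N)\otimes N^{-1}\to V$ is injective. They form an open substack of the irreducible stack of all such $V$, and the determinant of the evaluation map sends this substack to $|H|$. A general member of $|H|$ is a sum of three non-canonical divisors $B_i$ of degree two, so it is the image of $\bigoplus_i\cO(B_i)\otimes N^{-1}$. Hence $E^\natural$ lies in this substack, and its divisor $D$ is generic and therefore reduced. The $A$-module $H^0(E\otimes N)$ is free of rank one, and a generator gives the sequence.
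\end{proof}

\subsection{Brauer classes via norms}
Let $L_1,L_2$ be cubic \'etale algebras over a field $F$. Let $P_1$, $P_2$ and $P$ be the tori of units of $L_1$, $L_2$ and $L_1\otimes L_2$, and put
\[
\widetilde P=\{(z,y)\in P\times\Gm:\ \Nm(z)=y^3\}.
\]
Define tori $S$ and $\widetilde S$ as the cokernels of
\begin{align*}
P_1\times P_2&\longrightarrow P, &(a_1,a_2)&\longmapsto a_1/a_2,\\
P_1\times P_2&\longrightarrow \widetilde P, &(a_1,a_2)&\longmapsto (a_1/a_2,\ \Nm_{L_1/F}(a_1)/\Nm_{L_2/F}(a_2)).
\end{align*}
Both maps have kernel $\Gm$, so $\widetilde S\to S$ is an isogeny with kernel $\mu_3$. There are connecting homomorphisms
\begin{align*}
\partial&:S(F)\longrightarrow H^1(F,(P_1\times P_2)/\Gm)=\ker\big(\Br(F)\to\Br(L_1\times L_2)\big),\\
c&:S(F)\longrightarrow H^1(F,\mu_3)=F^\times/F^{\times3}.
\end{align*}
The map $\partial$ is surjective by Hilbert's Theorem 90, and its values are killed by $3$. The kernels of $\partial$ and $c$ are the images of $P(F)$ and $\widetilde S(F)$. Finally, $(z,y)\mapsto(z^{-1},y^{-1})$ induces an isomorphism $s\mapsto s^*$ from the torus $S$ of $(L_1,L_2)$ to that of $(L_2,L_1)$. It is compatible with the identity of $P_1\times P_2$ and inverts $\mu_3$, so
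\begin{equation}\label{swap}
\partial(s^*)=\partial(s),\qquad c(s^*)=c(s)^{-1}.
\end{equation}

\begin{lemma}\label{torus}
The torus $\widetilde S$ is $F$-rational. An element of $F^\times$ lies in the image of $c$ if and only if it is a norm from both $L_1$ and $L_2$.
\end{lemma}
\begin{proof}
Over $\overline F$ write $z=(z_{ij})$. The character $y^{-e}\prod z_{ij}^{n_{ij}}$ of $\widetilde P$ is trivial on $P_1\times P_2$ exactly when all row and column sums of $(n_{ij})$ equal $e$. So the character lattice of $\widetilde S$ is the group of integral $3\times3$ matrices with equal row and column sums, modulo the matrix with all entries $1$. This lattice has rank four and is generated by the six permutation matrices. The three even ones sum to zero, as do the three odd ones, and by rank there are no further relations.

The permutation matrices are the bijections between the geometric points of $L_1$ and of $L_2$. These bijections and their division into two triples define \'etale algebras $F\subset F_2\subset F_6$ of degrees $2$ and $6$. We have shown that $\widetilde S$ is the Weil restriction to $F$ of the norm one torus of $F_6/F_2$, with $\mu_3$ embedded as scalars. Tori of dimension two are rational \cite[Section 4.9]{Vo}, so $\widetilde S$ is rational. Moreover $H^1(F,\widetilde S)=F_2^\times/\Nm(F_6^\times)$. Thus $a\in F^\times$ is in the image of $c$ if and only if it is a norm from $F_6$ to $F_2$.

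Since $a^3$ is a norm from any cubic algebra, all the norm conditions in question can be tested after quadratic extensions of $F$. So we may assume that $L_j$ is the cyclic algebra of a character $\chi_j\in H^1(F,\Z/3)$. Then $F_2=F\times F$, and $F_6$ is the product of the cyclic algebras of $\chi_1+\chi_2$ and $\chi_1-\chi_2$. Now $a$ is a norm from the cyclic algebra of $\chi$ if and only if $\chi\cup a=0$ in $\Br(F)$. The lemma follows, as $\chi_1\pm\chi_2$ generate the same group as $\chi_1,\chi_2$.
\end{proof}

In the next proposition the sextic algebra is a product of two cubic algebras only over a completion.

\begin{proposition}\label{extend}
Let $L_1,L_2$ be cubic field extensions of $F$, and let $s_0\in S(F)$. Let $w_0\in F$ and $\widehat F=F((w-w_0))$. Suppose given an \'etale $F(w)$-algebra $\Lambda$ of degree six and $\psi\in\Lambda^\times$ such that
\begin{enumerate}
\item $\Nm_{\Lambda/F(w)}(\psi)$ is a cube;
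\item $\Lambda\otimes\widehat F\cong(L_1\times L_2)\otimes_F\widehat F$, and the first component of $\psi$ has norm $c(s_0)$ in $\widehat F^\times/\widehat F^{\times3}$.
\end{enumerate}
Then there is a class $\alpha\in\Br(F(w))$ of index dividing three which is split by $\Lambda$ and equals $\partial(s_0)$ over $\widehat F$.
\end{proposition}
\begin{proof}
Let $\Sigma$ be the \'etale $F(w)$-algebra of degree $20$ whose geometric points are the three-element subsets of the geometric points of $\Lambda$. The universal subset and its complement give $\Lambda\otimes\Sigma=\Lambda_1\times\Lambda_2$. Write $\psi=(\psi_1,\psi_2)$ accordingly, and let $S_\Sigma$ and $\widetilde S_\Sigma$ be the tori of $(\Lambda_1,\Lambda_2)$. By (1), the element $\Nm(\psi_1)\in\Sigma^\times$ equals $\Nm(\psi_2)^{-1}$ up to a cube, so it is a norm from both factors. By Lemma \ref{torus} there is $s\in S_\Sigma(\Sigma)$ with $c(s)=\Nm(\psi_1)$.

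By (2) we have $\Sigma\otimes\widehat F=\widehat F\times\widehat F\times\Sigma'$, where the first two factors are the subsets defined by $L_1$ and $L_2$. At the first of these two places $c(s)=c(s_0)$. At the second $c(s)=c(s_0)^{-1}=c(s_0^*)$, by (1) and \eqref{swap}. So at these places $s$ differs from $s_0$, respectively $s_0^*$, by a local point of $\widetilde S_\Sigma$. This torus is rational and hence satisfies weak approximation. The kernel of $\partial$ over $\widehat F$ is open, because $P\to S$ is smooth. After multiplying $s$ by a point of $\widetilde S_\Sigma(\Sigma)$, we may therefore assume that $\partial(s)=\partial(s_0)$ at both places.

Every other three-element subset meets the points of $L_1$ or those of $L_2$ in exactly one element. So $\Lambda$ has a rational point over each factor of $\Sigma'$. Since $\partial(s)$ is split by $\Lambda\otimes\Sigma$, it vanishes over $\Sigma'$. Put
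\[
\alpha=2\,{\rm cores}_{\Sigma/F(w)}\,\partial(s).
\]
Corestriction commutes with base change. Hence $\alpha$ is split by $\Lambda$, and over $\widehat F$ it equals $4\partial(s_0)=\partial(s_0)$. Its index divides six, and it is a power of three because $3\alpha=0$.
\end{proof}

\subsection{Pencils via Chern classes}
Let $C^{(3)}$ be the third symmetric power of $C$, which is a $\P^1$-bundle over $\Pic^3(C)$. Put
\[
Z=\{(G_1,G_2)\in C^{(3)}\times C^{(3)}:\ G_1+G_2\in|H|\}.
\]
This is a $\P^1\times\P^1$-bundle over $\Pic^3(C)$, and $Z\to|H|$ has degree $20$. Let $(D_1,D_2)$ be the generic point of $Z$.

\begin{proposition}\label{pencil}
Let $F$ be an extension of $k(Z)$ over which $D_j=\Spec L_j$ for cubic fields $L_1,L_2$. Let $u_j\in L_j^\times$ be such that $([u_1],[u_2])$ lies over the generic point of the $k(Z)$-variety $\P(\cO_{D_1})\times\P(\cO_{D_2})\cong\P^2\times\P^2$. Then there are a finite extension $F'/F$ of degree prime to three and functions $t,\psi\in F'(C)^\times$ such that
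\begin{enumerate}
\item $t:C_{F'}\to\P^1$ has degree six, and $D_1+D_2$ is its fibre over some $t_0\in F'^\times$;
\item $t$ has a simple zero at an $F'$-rational point;
\item $\Nm_{F'(C)/F'(t)}(\psi)=t$;
\item $\psi|_{D_j}\in F'^\times u_j$ for $j=1,2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Consider
\[
W=\{(G_1,G_2,Q_1,Q_2)\in Z\times C\times C:\ G_1+Q_1\sim G_2+Q_2\}.
\]
It is the fibre product of two maps to $\Pic^0(C)$. The first, $(G_1,G_2)\mapsto G_1-G_2=2G_1-H$, is smooth. The second, $(Q_1,Q_2)\mapsto Q_2-Q_1$, is generically finite of degree two. So $W$ is smooth and projective of pure dimension four, and it has degree two over $Z$. It is smooth over $C\times C$, and the fibres are disjoint unions of surfaces $|G_1|\times|G_2|$. A point of $W$ determines, up to a scalar, a function $\psi$ with
\begin{equation}\label{div}
{\rm div}(\psi)=G_1+Q_1-G_2-Q_2.
\end{equation}
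We look for a point at which (4) holds.

\textbf{Step 1: a Chern number.}
Let $\Gamma_i=G_i+Q_i$ denote the universal divisors on $C\times W$. By the seesaw principle $\cO(\Gamma_1)\cong\cO(\Gamma_2)\otimes\lambda$ for a line bundle $\lambda$ on $W$. The canonical sections give maps $\sigma_1:\cO\to\cO(\Gamma_1)$ and $\sigma_2:\lambda\to\cO(\Gamma_1)$. On $W_F$ let $\cV_j$ be the rank three bundle obtained by pushing forward the restriction of $\cO(\Gamma_1)$ to $D_j\times W_F$. Let
\[
W'=\P(\cO\oplus\lambda)\times_{W_F}\P(\cO\oplus\lambda),
\]
a sixfold with tautological subbundles $\cO_j(-1)\subset\cO\oplus\lambda$. The maps
\[
\cO_j(-1)\longrightarrow\cV_j,\qquad(a_j,b_j)\longmapsto(a_j\sigma_1-b_ju_j\sigma_2)|_{D_j}\qquad(j=1,2)
\]
form a section $\theta$ of a bundle of rank six on $W'$. We compute its top Chern number $e$ modulo three.

Let $\gamma_i$ and $q_i$ be the numerical classes on $W$ of the divisors $\{x_0\in G_i\}$ and $\{Q_i=x_0\}$, and put $\xi_i=\gamma_i+q_i$. Then $\lambda$ has class $\xi_1-\xi_2$. Over $\overline F$, each $\cV_j$ is a sum of three line bundles of class $\xi_1$. Thus $c_3(\cV_j\otimes\cO_j(1))$ pushes forward from $\P(\cO\oplus\lambda)$ to $\xi_1^2+\xi_1\xi_2+\xi_2^2$. Since $q_i^2=0$, we get
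\[
e=(\xi_1^2+\xi_1\xi_2+\xi_2^2)^2\equiv(\xi_1-\xi_2)^4\equiv(\xi_1-\xi_2)(\gamma_1^3-\gamma_2^3)\pmod 3.
\]
The class $\gamma_1^3$ is represented by the locus where $G_1$ is a fixed general divisor. This locus consists of two copies of the line $|H-G_1|$, and $Q_1,Q_2$ are constant on each. So $\xi_1\gamma_1^3=0$ and $\xi_2\gamma_1^3=2$. The same holds with the indices exchanged. Hence $e\equiv-4\pmod3$.

\textbf{Step 2: four special zeros.}
The class $D_1-D_2$ is the generic point of $\Pic^0(C)$. So there are two geometric points of $W$ over $(G_1,G_2)=(D_1,D_2)$, and $W\to Z$ is \'etale at both. They are defined over an extension of $F$ of degree at most two, so their $Q_i$ do not lie on $D_1+D_2$. At such a point $\sigma_1$ vanishes on $D_1$ and is invertible on $D_2$, while the reverse holds for $\sigma_2$. So there is exactly one zero of $\theta$ above it, given by $b_1=a_2=0$.

We claim that this zero is reduced and isolated. Normalize $a_1=b_2=1$. A tangent vector to $W'$ is a quadruple $(\tau_1,\tau_2,\dot b_1,\dot a_2)$, where $\tau_j\in H^0(\cO_{D_j}(D_j))$ is a tangent vector to $C^{(3)}$ and
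\[
\delta_1(\tau_1)+\delta_2(\tau_2)=0.
\]
Here $\delta_j:H^0(\cO_{D_j}(D_j))\to H^1(\cO_C)$ is the connecting map, which is surjective because $h^1(D_j)=0$. The derivative of $\theta$ vanishes on this vector exactly when
\[
\tau_1=\dot b_1\,u_1\varepsilon_1,\qquad\tau_2=\dot a_2\,u_2^{-1}\varepsilon_2,
\]
for certain generators $\varepsilon_j$ of $\cO_{D_j}(D_j)$ defined over $\overline{k(Z)}$. By the genericity of $([u_1],[u_2])$, the vectors $\delta_1(u_1\varepsilon_1)$ and $\delta_2(u_2^{-1}\varepsilon_2)$ are linearly independent in the plane $H^1(\cO_C)$. So the tangent vector is zero, which proves the claim.

The same argument applies to $(G_1,G_2)=(D_2,D_1)$. We obtain four geometric zeros of multiplicity one. The localized top Chern class of $\theta$ is a zero-cycle of degree $e$ on its zero scheme \cite[Section 14.1]{Fu}. Its part away from the four special zeros has degree
\[
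e-4\equiv-8\not\equiv0\pmod3.
\]
Hence $\theta$ has a non-special zero whose residue field $F'$ has finite degree prime to three over $F$. Let $p=(G_1,G_2,Q_1,Q_2)\in W(F')$ be its image, and choose $\psi$ as in \eqref{div}.

\textbf{Step 3: the point $p$ is generic.}
Each $D_j$ is still a closed point of degree three over $F'$. So it contains neither $Q_1$ nor $Q_2$, and it either equals $G_i$ or is disjoint from it. If $D_j$ is disjoint from $G_1+G_2$, then $\sigma_1$ and $\sigma_2$ are invertible on $D_j$, and $\theta=0$ gives $\psi|_{D_j}\in F'^\times u_j$.

Suppose that $G_i=D_j$ for some $i,j$, and let $j'\neq j$ be the other index. Since the zero is not special, $D_{j'}$ is disjoint from $G_1+G_2$, so $[\psi|_{D_{j'}}]=[u_{j'}]$. The condition $G_i=D_j$ defines a curve in $W_{k(Z)}$. Hence $[\psi|_{D_{j'}}]$ is defined over a field of transcendence degree at most one over $k(Z)$. This contradicts the genericity of $[u_{j'}]$ in $\P^2$.

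Therefore $D_1+D_2$ is disjoint from $G_1+G_2$, and (4) holds. The rational map $W_{k(Z)}\dashrightarrow\P^2\times\P^2$ given by $([\psi|_{D_1}],[\psi|_{D_2}])$ sends $p$ to the generic point. As $\dim W=4$, it follows that $(p,(D_1,D_2))$ lies over a generic point of $W\times Z$.

\textbf{Step 4: the pencil.}
By Step 3 we have $Q_1\neq Q_2$, and each class $[G_i]$ is generic in $\Pic^3(C)$. So the pencils $|G_i|$ have no base points. The $G_i$ are generic members of these pencils over the field of definition of $(Q_1,Q_2)$, so they avoid $Q_1$ and $Q_2$. Let $\varphi$ be a function with divisor $(D_1+D_2)-(G_1+G_2)$. It has degree six. The divisor $D_1+D_2$ is generic in $|H|$ over the field of definition of $p$, and $H$ is very ample. Hence $\varphi$ is unramified at $Q_1$, and $\varphi(Q_1)\neq\varphi(Q_2)$.

Put $t=\Nm_{F'(C)/F'(\varphi)}(\psi)$. Both $G_1$ and $G_2$ lie over $\varphi=\infty$, so by \eqref{div} the divisor of $t$ on $\P^1$ is $\varphi(Q_1)-\varphi(Q_2)$. Thus $F'(t)=F'(\varphi)$, and (1), (2) and (3) follow.
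\end{proof}

\subsection{The rational curve and proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
We must show that $\zeta=[\eta]-[o]$ vanishes in $\CH_0(X_K)$. The algebra $A$ splits over an extension of degree dividing three, so $3\zeta=0$ by Theorem \ref{class}(1). On $3$-torsion classes, base change is injective for finite extensions of degree prime to three and for purely transcendental extensions. It is therefore enough to show that $\eta$ is $R$-equivalent to $o$ after a tower of such extensions. We write $F$ for the current field of the tower.

Let $D$ and $T$ be as in Lemma \ref{divisor}. Since $Z\to|H|$ has degree $20$, after an extension of degree prime to three we have $k(Z)\subset F$ and $D=D_1+D_2$. If $A_F$ is split, we are done by Theorem \ref{class}(1). Otherwise the cubic algebras $L_j=\cO_{D_j}$, which split $A_F$, are fields. Write $[A_F]=\partial(s_0)$ with $s_0\in S(F)$. By Lemma \ref{torus} there are $u_j\in L_j^\times$ with
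\begin{equation}\label{norms}
\Nm(u_1)=c(s_0),\qquad\Nm(u_2)=c(s_0)^{-1}\qquad\text{modulo cubes}.
\end{equation}
Adjoin six variables to $F$ and multiply $u_j$ by the cube of the generic element of $L_j$. This preserves \eqref{norms} and makes $([u_1],[u_2])$ generic. By Proposition \ref{pencil}, after one more extension we have functions $t,\psi\in F(C)$ as in that proposition.

By its parts (3) and (4) and by \eqref{norms}, the element $t_0=\Nm(\psi|_{D_1})\Nm(\psi|_{D_2})$ is a cube, say $t_0=w_0^3$. Put $w^3=t$ and $\Lambda=F(C)\otimes_{F(t)}F(w)$. Let $B$ be the local ring of the $w$-line at $w_0$. The equation $t=w^3$ defines a divisor $\widetilde D\subset C_B$ which is finite \'etale over $B$, with closed fibre $D$ and generic fibre $\Spec\Lambda$. The norm of $\psi\in\Lambda$ is $w^3$. So the first hypothesis of Proposition \ref{extend} holds, and the second follows from \eqref{norms} and Hensel's lemma. Let $\alpha\in\Br(F(w))$ be the resulting class.

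The class $\alpha$ is unramified at $w_0$ with value $[A_F]$, and its index divides three. So it is represented by an Azumaya $B$-algebra $\widetilde A$ of degree three with closed fibre $A_F$. This algebra splits over $\Lambda$, hence over the regular semilocal scheme $\widetilde D$. Let $\widetilde T$ be a module over $\widetilde A\otimes\cO_{\widetilde D}$ which is free of rank three over $\cO_{\widetilde D}$. Its closed fibre is isomorphic to $T_F$, since such a module over $A\otimes\cO_D$ is unique. By Lemma \ref{divisor}, the class
\[
[\widetilde A\otimes N^{-1}]+[\widetilde T]\in K_0(C_B,\widetilde A)
\]
restricts to $[E_F]$. Proposition \ref{lift} and Remark \ref{det} now give a morphism $\Spec B\to M$. It extends to $f:\P^1_F\to X$ with $f(w_0)=\eta$, and the algebra at the generic point of $\P^1_F$ has class $\alpha$.

Finally, $t$ has a simple zero at a rational point of $C_F$. So $\Lambda\otimes F((w))$ has $F((w))$ as a factor, and $\alpha$ splits over $F((w))$. By Theorem \ref{class}(1), the point of $X(F((w)))$ defined by $f$ is $R$-equivalent to $o$. Specializing, we find that $f(0)$ is $R$-equivalent to $o$ in $X(F)$. Hence so is $\eta=f(w_0)$.
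\end{proof}

\section{Applications}

We now prove Theorems \ref{six} and \ref{isog}. The genus and $h$ are again arbitrary. Let $(\mathrm P)$ be one of the three properties: retract rational, $\A^1$-connected, stably $\A^1$-connected. Recall that a variety is retract rational if the identity of some dense open subset factors through an open subset of an affine space. In this case the proof below uses Saltman's lifting criterion \cite{Sa}.

\begin{lemma}\label{compare}
Let $Y$ be a smooth variety, $A$ an Azumaya algebra of degree $h$ on $Y$, and $\beta\in K_0(C_Y,A)$ a class which vanishes on all geometric fibres. Suppose that for every dense open $U\subset Y$ and every field $F$, every pair over $F$ is isomorphic to $(A_y,\beta_y)$ for some $y\in U(F)$. If $Y$ has $(\mathrm P)$, then so does $M=M_C(h)$.
\end{lemma}
\begin{proof}
Let $K=k(M)$. Suppose first that $Y$ is retract rational. Choose $U\subset Y$ whose identity factors through an open subset of an affine space, and choose $y\in U(K)$ with the same pair as $\eta$. Embed an affine open subset of $M$ in some $\A^n$, and let $B$ be the local ring of $\A^n$ at $\eta$. By the choice of $U$, the point $y$ lifts to $U(B)$. Pulling back $A$ and $[A]+\beta$ gives lifts of $\cA_\eta$ and $[\cE_\eta]$ to $B$. By Proposition \ref{lift} and Remark \ref{det}, the point $\eta$ extends to a morphism $\Spec B\to M$. This spreads out to the required retraction.

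For the other two properties, apply Theorem \ref{class}(2) over $k(Y)$ and spread out. We get a dense open $U\subset Y$ and a morphism $f:U\to M$ such that $f(y)$ has the pair $(A_y,\beta_y)$ for every field-valued point $y$. Choose a smooth projective compactification $\overline U$ such that $f$ extends to $\overline U\to X$. Take $y\in U(K)$ with the same pair as $\eta$, and take $y_0\in U(k)$. By Theorem \ref{class}(1), $\eta$ is $R$-equivalent to $f(y)$. By hypothesis $y$ is $R$-equivalent, respectively rationally equivalent, to $y_0$ on $\overline U_K$. Hence the same relation holds between $\eta$ and the $k$-point $f(y_0)$.
\end{proof}

The next proof uses the primary decomposition of a central simple algebra, as in Schofield's treatment of matrix invariants \cite{Sc}.

\begin{proof}[Proof of Theorem \ref{six}]
By \eqref{ks} it is enough to treat $M_C(h)$ for $h\mid6$. The cases $h=1,2$ are rational and $h=3$ is Theorem \ref{main}. For $h=6$, take $Y=M_C(2)\times M_C(3)$, which is stably $\A^1$-connected. Let $\cA_2,\cA_3$ be the universal algebras on the two factors, and let $\beta_i=[\cE_i]-[\cA_i]$ be the universal classes. On $Y$ put
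\[
A=\cA_2\otimes\cA_3,\qquad\beta=\beta_2\otimes\cA_3+\cA_2\otimes\beta_3.
\]

Let $(A',b)$ be a pair of degree six over $F$, and write $A'=A_2\otimes A_3$ with $\deg A_i=i$. Let $b_i\in SK_0(C_F,A_i)$ be obtained from $b$ by restriction of scalars. The $A_3$-bimodule $A_3\otimes_FA_3$ is a sum of nine copies of $A_3$, so $b_2\otimes A_3=9b$. In the same way $A_2\otimes b_3=4b$. Hence
\[
b=b_2\otimes A_3+A_2\otimes(-2b_3).
\]
It remains to realize $(A_2,b_2)$ and $(A_3,-2b_3)$ by a point of a given dense open $U\subset Y$. Choose $(y_2,y_3)\in U(k)$. The proof of Theorem \ref{class}(2) gives rational maps $\A^1_F\dashrightarrow M_C(i)$ which pass through $y_i$ at a closed point, and whose values at $F$-points have the prescribed pairs. Their product meets $U$, so it sends a general $F$-point of $\A^2_F$ into $U$. Lemma \ref{compare} now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{isog}]
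A class $\gamma\in K_0(C'\times C)$ defines a Fourier--Mukai transform
\[
\Phi_\gamma:K_0(C'_Y,A)\longrightarrow K_0(C_Y,A),\qquad\xi\longmapsto Rq_*(p^*\xi\otimes\gamma),
\]
where $p$ and $q$ are the projections, and $Y$ is a smooth variety or the spectrum of a field. These transforms commute with base change, so they preserve $SK_0$, and they compose by convolution of kernels. An external product $\gamma=a'\boxtimes a$ acts through $\xi\mapsto\chi(\xi\otimes a')\in K_0(A)$. Over a field $F$, the group $K_0(A)$ injects into $K_0(A_{\overline F})$. So external products act as zero on $SK_0$.

For $A=k$, the transform $\Phi_\gamma$ acts on classes of rank and degree zero and so induces a map $J'(k)\to J(k)$. On a smooth surface, the classes of rank zero and trivial determinant are generated by the classes of points. Therefore, modulo external products, $\gamma$ is the class of the line bundle $\cP=\det\gamma$. The induced map is then the usual homomorphism $J'\to J$ attached to $\cP$. Every homomorphism arises in this way, and it is zero only if $\cP$ is an external product. It follows that the action of $\Phi_\gamma$ on $SK_0$ depends only on the induced homomorphism of Jacobians, compatibly with sums and composition.

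Choose $\gamma$ inducing the given map $J'\to J$. For every central simple $F$-algebra $A$ of degree $h$, the composite
\[
SK_0(C_F,A)\longrightarrow SK_0(C'_F,A)\xrightarrow{\ \Phi_\gamma\ }SK_0(C_F,A)
\]
is multiplication by an integer prime to $h$. These groups are killed by $h$, so $\Phi_\gamma$ is surjective. Take $Y=M_{C'}(h)$, with its universal algebra $\cA'$ and the class $\beta=\Phi_\gamma([\cE']-[\cA'])$. By this surjectivity and Theorem \ref{class}(2) for $C'$, the hypothesis of Lemma \ref{compare} holds. This proves the first assertion. The second follows from it and \eqref{ks}, because the three properties are stable birational invariants.
\end{proof}

The following question is left open. By Theorem \ref{isog}, its answer depends only on the Jacobian of $C$ up to isogenies of degree prime to three.

\begin{question}
Is $M_C(3)$ $\A^1$-connected for a curve $C$ of genus two?
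\end{question}

\end{document}
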